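\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=30truemm,bottom=30truemm,left=25truemm,right=25truemm]{geometry}

\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\Sha}{\mathord}{mcy}{"58}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\ol}[1]{\overline{#1}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\cyc}{cyc}
\numberwithin{equation}{section}

\theoremstyle{plain}
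\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\title[On Eisenstein classes and Tate--Shafarevich groups]
{On Eisenstein classes and Tate--Shafarevich groups of elliptic curves over cyclotomic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every prime $p$, infinitely many elliptic curves over $\Q$ have an element of order $p$ in their Tate--Shafarevich group over $\Q(\mu_p)$.
More generally, for any $n$ prime to $6$, we construct elements of order $n$ over any abelian number field containing $\mu_n$.
The curves have good reduction and surjective mod $p$ representation at each prime $p$ dividing $n$.
As an application, we obtain abelian varieties over $\Q$ of dimension $\varphi(p-1)$ whose Tate--Shafarevich groups have $p$-torsion.
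\end{abstract}
\maketitle

\section{Introduction}\label{Intro}

The Tate--Shafarevich group $\Sha(E/K)$ of an elliptic curve $E$ over a number field $K$ measures the failure of the Hasse principle for torsors under $E$.
A basic problem is to decide whether, for given $K$ and a given prime $p$, there is an elliptic curve with $\Sha(E/K)[p]\neq 0$.
The answer is expected to be positive in all cases.
Over $\Q$, the group $\Sha(E/\Q)[p]$ is known to be unbounded for $p=2,3,5,7,13$ (see Cassels \cite{Cas64}, Kramer \cite{Kra83}, Fisher \cite{Fis01} and Matsuno \cite{Mat07}).
For large $p$ it is not known to be ever non-zero.

Results for arbitrary $p$ are available over fields which depend on $p$.
Kloosterman \cite{Klo05} works over fields of definition of points on modular curves, so that his curves have a $p$-isogeny.
Matsuno \cite{Mat09} treats cyclic fields of degree $p$.
Clark--Sharif \cite{CS10} show that $\Sha[p]$ of any given curve grows in suitable extensions of degree $p$.
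To our knowledge, every construction which works for all large $p$ relies either on a $p$-isogeny or on a field extension of degree divisible by $p$.

In this paper, we settle the problem for $p\geq5$ and all abelian fields containing the $p$-th roots of unity (Theorem \ref{thm:main} below).
The basic case is $K=\Q(\mu_p)$.
Here the degree is prime to $p$, and our curves are defined over $\Q$ and have no $p$-isogeny over $K$.
The elements of $\Sha(E/K)$ come from $K_2$ of the curve.

We also give an application to abelian varieties over $\Q$ (Theorem \ref{thm:app}).
In that setting, Shnidman--Weiss \cite{SW22} and Flynn--Shnidman \cite{FS25} found geometrically simple examples with $\Sha[p]\neq0$ for every $p$.
Our examples have dimension $\varphi(p-1)$, but they are geometrically isogenous to powers of elliptic curves.

\subsection{Main results}\label{ss:main}

We write $\chi_{\cyc}$ for the cyclotomic character.
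Whenever we speak of infinitely many elliptic curves, their $j$-invariants are understood to be distinct.

\begin{thm}\label{thm:main}
Let $n>1$ be an integer prime to $6$, and let $K/\Q$ be a finite abelian extension with $\mu_n\subset K$.
Then infinitely many elliptic curves $E/\Q$ have the following properties.
\begin{itemize}
\item[(1)] For every prime $p\mid n$, the curve $E$ has good reduction at $p$, and $\Gal(\ol{\Q}/\Q)\to\Aut(E[p])$ is surjective.
\item[(2)] There is an element $s\in\Sha(E/K)$ of order $n$ such that $\sigma s=\chi_{\cyc}(\sigma)^{-1}s$ for all $\sigma\in\Gal(K/\Q)$.
\end{itemize}
\end{thm}

The theorem is unconditional. In particular, we do not assume that $\Sha(E/K)$ is finite.

The proof has three steps.
In \S\ref{s:eis}, we attach a class in $H^1(\Q,E[m]\otimes\mu_m)$ to an elliptic curve with a point of order $3$, where $m$ is a power of $p$.
This is a version modulo $m$ of Beilinson's Eisenstein class \cite{Bei86}, written by Soul\'e's twisting construction (\cite{Sou87}; see also \cite{Kin15}).
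Its computation at multiplicative primes is an analogue of the boundary formulas of Bloch--Grayson \cite{BG86} and Schappacher--Scholl \cite{SS91}.
The class belongs to the $L$-value at $2$ rather than to the central value, but the Tate twist disappears over $K$.
The main point is that we can choose the curve so that the class satisfies all the local conditions of the usual Selmer group.

In \S\ref{s:descent}, we use descent via the $3$-isogeny to rule out that the class comes from a point.
Only one isotypic part of the Mordell--Weil group matters, and many bad primes have no effect on this part.
This use of such primes, together with auxiliary primes chosen by the Chebotarev density theorem, follows Mazur--Rubin \cite{MR18}.

In \S\ref{s:construction}, we meet the requirements of both steps at once by solving a ternary equation in primes.
Additive prime number theory was applied to the same family of curves, for another purpose, by Byeon--Jeon--Kim \cite{BJK09}.

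\begin{rem}
The assumption $\mu_n\subset K$ is what allows us to remove the Tate twist.
We do not solve the problem for $K=\Q$.
\end{rem}

Our second result collects some consequences for $n=p$. It is proved in \S\ref{s:prime}.

\begin{thm}\label{thm:app}
Let $p$ be a prime.
\begin{itemize}
\item[(i)] If a number field $K$ contains $\mu_p$ and has degree prime to $p$, then $\Sha(E/K)[p]\neq0$ for infinitely many $E/\Q$.
\item[(ii)] If $p\equiv3\pmod 4$, the same conclusion holds for the maximal real subfield of $\Q(\mu_p)$.
\item[(iii)] If $p\geq5$, there are infinitely many pairwise non-isogenous abelian varieties $J/\Q$ of dimension $\varphi(p-1)$ such that $J(\Q)$ is finite and $\Sha(J/\Q)[p]\neq0$.
\end{itemize}
\end{thm}

\section{Preliminary}\label{s:prelim}

\subsection{Elliptic curves with a point of order three}

We consider the curves
\[
E_{a,b}:\ y^2+axy+by=x^3,\qquad \Delta=b^3(a^3-27b),\qquad c_4=a(a^3-24b).
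\]
Over any field in which $\Delta\neq0$, the point $P=(0,0)$ has order $3$.
If moreover $a\neq0$, then $(E_{a,b},P)\simeq(E_{1,b/a^3},P)$.
The function
\[
f:=\frac{y}{y+ax+b}
\]
is characterized by $\operatorname{div}(f)=3(P)-3(-P)$ and $f(O)=1$.

\begin{lem}\label{lem:surj}
Let $p\geq5$ be a prime and $E=E_{a,b}$ with $a,b\in\Q$.
Suppose that $\ord_\ell j(E)$ is negative and prime to $p$ for some prime $\ell\neq p$.
Then $\Gal(\ol\Q/\Q)\to\Aut(E[p])$ is surjective, unless $j(E)$ lies in a finite set depending only on $p$.
\end{lem}
\begin{proof}
If $E[p]$ is reducible, then $E$ gives a point of $X_0(3p)(\Q)$, and this set is finite (\cite{Maz78}, \cite{Ken82}).
By the theory of the Tate curve, the image contains an element of order $p$.
An irreducible subgroup with such an element contains ${\rm SL}_2(\F_p)$ \cite[Proposition 15]{Ser72}.
Finally, the determinant is surjective.
\end{proof}

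\subsection{Tate uniformization}

Let $a,b\in\Z$ with $\Delta\neq0$, and put $E=E_{a,b}$.
We say that a prime $\ell$ is of \emph{type I} if $\ell\mid b$ and $\ell\nmid a$.
It is of \emph{type II} if $\ell\nmid 3b$ and $\ell\mid a^3-27b$.
For $u,v\in\ol\Q_\ell^\times$, we write $u\sim v$ if $|u/v-1|<1$.
We refer to \cite[Chapter V]{Sil94} for the Tate curve $\ol\Q_\ell^\times/q^\Z$.

\begin{lem}\label{lem:tate}
\begin{itemize}
\item[(1)] Let $\ell$ be of type I.
Then $E$ is a Tate curve over $k=\Q_\ell$, with $q\sim(b/a^3)^3$.
For a suitable uniformization, $P$ corresponds to an element $\tau\in k$ with $\tau^3=q$, and
\[
f(w)\sim\begin{cases} w&\text{if } |\tau|<|w|<|\tau|^{-1},\\ -q/w^2&\text{if } |\tau|^2<|w|<|\tau|.\end{cases}
\]
\item[(2)] Let $\ell$ be of type II.
Then $E$ is a Tate curve over an extension $k/\Q_\ell$ of degree at most $2$, and we can take $k=\Q_\ell$ if $\ell\equiv1\pmod3$.
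The point $P$ corresponds to a cube root of unity $\rho$, and $f(w)\sim-1$ for $|q|<|w|<1$.
\end{itemize}
\end{lem}
\begin{proof}
In both cases $c_4$ is a unit, so the reduction is multiplicative.
Put
\[
\theta(w):=(1-w)\prod_{i\geq1}(1-q^iw)(1-q^i/w).
\]
Then $\theta(qw)=\theta(1/w)=-\theta(w)/w$, and $\theta(w)\sim1$ for $|q|<|w|<1$.

(1) The reduction $y^2+axy=x^3$ has a split node, and $q\sim\Delta/c_4^3\sim(b/a^3)^3$.
The point $P$ reduces to the node, so it is represented by a cube root of $q$ or of $q^2$ in $k$.
Composing the uniformization with $-1$ if necessary, we are in the first case.
The function $w\,\theta(\tau/w)^3/\theta(\tau w)^3$ is $q$-periodic, has the divisor of $f$, and takes the value $1$ at $w=1$.
Hence it equals $f$.
This gives the first estimate.
For the second, use $\theta(\tau/w)=-(\tau/w)\theta(w/\tau)$.

(2) Since $b$ is a unit, $P$ reduces to a smooth point of order $3$.
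A non-split one-dimensional torus over $\F_\ell$ has $\ell+1$ points, so the reduction is split if $\ell\equiv1\pmod 3$.
As $P$ lies on the identity component, it corresponds to a cube root of unity $\rho$.
As in (1), we find $f(w)=-\theta(w/\rho)^3/\theta(\rho w)^3$, and the claim follows.
\end{proof}

\section{Eisenstein class}\label{s:eis}

In this section, we fix a prime $p\geq5$ and a power $m>1$ of $p$.

\subsection{Definition of the class}

Let $Y:=\Spec\Z[1/p][a,b,\Delta^{-1}]$, and let $\cE/Y$ be the elliptic curve $E_{a,b}$.
The map $\pi:\cE[m]\to Y$ is finite \'etale.
In every fibre, including those of characteristic $3$, the point $P$ has order $3$.
Thus $\cE[m]$ does not meet the sections $\pm P$, and $f$ restricts to a unit on $\cE[m]$.
Let $\kappa(f)\in H^1(\cE[m],\mu_m)$ be its Kummer class, and let $R$ be the tautological section of the sheaf $\pi^*\cE[m]$.

\begin{defn}\label{def:z}
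We put
\[
z:=\Tr_\pi\bigl(R\cup\kappa(f)\bigr)\in H^1(Y,\cE[m]\otimes\mu_m).
\]
For a field $k$ and $(a,b)\in Y(k)$, we write $z_{a,b}\in H^1(k,E_{a,b}[m]\otimes\mu_m)$ for the pullback of $z$.
We write $\bar z_{a,b}\in H^1(k,E_{a,b}[p]\otimes\mu_p)$ for its image under reduction of the coefficients modulo $p$.
\end{defn}

The trace commutes with base change.
Hence $z_{a,b}$ is given by the same formula over $k$, and it is functorial for isomorphisms of the pair $(E_{a,b},P)$.

\subsection{Local properties}

Let $E$ be a Tate curve over a local field $k$. There is an exact sequence
\begin{equation}\label{eq:tate}
0\to\mu_m\to E[m]\xrightarrow{\ \iota\ }\Z/m\to0,
\end{equation}
where $\iota(w)=i$ if $w^m=q^i$.
We also write $\iota$ for the induced map
\[
H^1(k,E[m]\otimes\mu_m)\to H^1(k,\mu_m)=k^\times/k^{\times m}.
\]

\begin{prop}\label{prop:mult}
Let $a,b\in\Z$ with $\Delta\ne0$, let $\ell\neq p$ be of type I or II, and let $k$ be as in Lemma \ref{lem:tate}.
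\begin{itemize}
\item[(1)] If $\ell$ is of type I, then $\iota(z_{a,b})=(b/a^3)^{c}$ for an integer $c$ prime to $p$.
\item[(2)] If $\ell$ is of type II, then $\iota(z_{a,b})=1$.
\end{itemize}
\end{prop}
\begin{proof}
The section $\iota(R)$ is constant on each fibre of $\iota$, and the trace of a Kummer class is the class of the norm.
Therefore
\[
\iota(z_{a,b})=\prod_{i\bmod m}N_i^{\,i},\qquad N_i:=\prod_{w^m=q^i}f(w)\in k^\times.
\]
Since $\ell\neq p$ and $m$ is odd, $-1$ and the principal units of $k$ are $m$-th powers.
In case (2), Lemma \ref{lem:tate} gives $N_i\sim-1$ for $0<i<m$, which proves the claim.

In case (1), let $i$ run over the integers with $-m/3<i<2m/3$.
By Lemma \ref{lem:tate}, we have $N_i\sim q^i$ for $i<m/3$ and $N_i\sim-q^{m-2i}$ for $i>m/3$.
As $m$ is prime to $6$, the sum of $i^2$ over all residues modulo $m$ vanishes.
With $h:=\lfloor m/3\rfloor$, we obtain $\iota(z_{a,b})=q^{c'}$, where
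\[
c'\equiv\sum_{|i|\le h}i^2-2\sum_{m/3<i<2m/3}i^2\equiv3\sum_{|i|\leq h}i^2=h(h+1)(2h+1)\pmod m.
\]
Now $3h\equiv-1$ or $-2\pmod m$, so $27c'\equiv\pm2\pmod m$.
Since $q\sim(b/a^3)^3$, we can take $c=3c'$.
\end{proof}

At $p$ itself, we use the extra automorphisms of the curves with $j=0$.

\begin{prop}\label{prop:atp}
There is an integer $N_p\geq1$ such that $z_{a,b}=0$ over $\Q_p$ for all $a\in p^{N_p}\Z_p$ and $b\in\Z_p^\times$.
\end{prop}
\begin{proof}
Let $\rho$ be a primitive cube root of unity.
The automorphism $\alpha(x,y)=(\rho x,y)$ of $E_{0,b}$ fixes $P$, so it fixes the restriction of $z_{0,b}$ to $\Q_p(\rho)$.
Since $1+\alpha+\alpha^2=0$, this restriction is killed by $3$.
Hence $6z_{0,b}=0$, and so $z_{0,b}=0$.

The class $z$ is represented by a torsor $Z\to Y$, which is finite \'etale.
We have $z_{a,b}=0$ if and only if $(a,b)$ lies in the image of $Z(\Q_p)$.
This image is open in $\Q_p^2$ and contains the compact set $\{0\}\times\Z_p^\times$.
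The proposition follows.
\end{proof}

\subsection{Non-triviality}

\begin{prop}\label{prop:nonzero}
There are an integer $b_p$ and infinitely many primes $\ell\nmid p\,b_p(1-27b_p)$ with the following property.
If $a,b\in\Z$ satisfy $\ell\nmid a$ and $b\equiv b_pa^3\pmod\ell$, then $\bar z_{a,b}\neq0$ in $H^1(\Q,E_{a,b}[p]\otimes\mu_p)$.
\end{prop}
\begin{proof}
Let $b_p$ be a large prime and put $E_0:=E_{1,b_p}$.
The prime $b_p$ is of type I for $E_0$, and $\ord_{b_p}j(E_0)=-3$.
By Proposition \ref{prop:mult} (1), $\bar z_{1,b_p}\neq0$.
By Lemma \ref{lem:surj}, the field $L:=\Q(E_0[p])$ has Galois group ${\rm GL}_2(\F_p)$.
The central element $-1$ acts as $-1$ on $E_0[p]\otimes\mu_p$, so
\[
H^1(L/\Q,E_0[p]\otimes\mu_p)=0.
\]
Hence $\bar z_{1,b_p}$ restricts to a non-zero homomorphism on $\Gal(\ol\Q/L)$.
By the Chebotarev density theorem, it is non-zero over $\Q_\ell$ for infinitely many primes $\ell\nmid p\,b_p(1-27b_p)$.

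Take such an $\ell$.
For any point of $Y(\Z_\ell)$, the pullback $M$ of $\cE[p]\otimes\mu_p$ satisfies
\[
H^1(\F_\ell,M)\simeq H^1(\Z_\ell,M)\hookrightarrow H^1(\Q_\ell,M).
\]
So the vanishing of $\bar z$ over $\Q_\ell$ depends only on the reduction of the point.
If $a,b$ are as in the statement, then $(E_{a,b},P)\simeq(E_0,P)$ over $\F_\ell$.
Thus $\bar z_{a,b}\neq0$.
\end{proof}

\section{Descent via the $3$-isogeny}\label{s:descent}

From now on, $n$ and $K$ are as in Theorem \ref{thm:main}.
In this section, we fix a prime $p\mid n$ and give a criterion for a part of the Mordell--Weil group to be finite (Proposition \ref{prop:rank}).

\subsection{Notation}

Let $F=F_p$ be the maximal $p$-extension of $\Q(\mu_p)$ inside $K$.
Then
\[
G:=\Gal(F/\Q)=H\times\Gamma\times\Pi,
\]
where $\Pi$ is a $p$-group, $\Gamma$ is the Sylow $3$-subgroup of $\F_p^\times$, and $H=H_p$ is the prime-to-$3$ part of $\F_p^\times$.
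The group $H$ is cyclic of even order and contains complex conjugation.
The inertia group at $p$ contains $H\times\Gamma$, and all other inertia groups at finite primes lie in $\Pi$.
We put $F_0:=F^\Gamma$ and $G_0:=\Gal(F_0/\Q)$.
The only quadratic subfield of $F$ is the one in $\Q(\mu_p)$; in particular, $\mu_3\not\subset F$.

Let $\varepsilon=\varepsilon_p\in\Z[1/\#H][H]$ be the sum of the idempotents of the faithful characters of $H$.
It acts on $\Z_3[G]$-modules and on $\Z_p[G]$-modules, and it is invariant under $\sigma\mapsto\sigma^{-1}$.
For $1\neq\sigma\in H$, the element $\sigma-1$ is invertible in $\varepsilon\Z_3[H]$.
Hence $\varepsilon$ kills every $\Z_3[H]$-module on which some $\sigma\neq1$ acts trivially.

We write $M/3$ for $M\otimes\Z/3$, and $\kappa_\lambda$ for the residue field at a prime $\lambda$.

\begin{defn}
A prime $\ell$ is \emph{$p$-negligible} if $\ell=p$, or if $\ell\equiv1\pmod3$ and the image of $\ell$ under $\F_p^\times\to H$ is non-trivial.
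It is \emph{$p$-admissible} if it splits completely in $F(\mu_3)$ and is a quadratic non-residue modulo every prime $p'\mid n$ with $p'\neq p$.
\end{defn}

A $p$-admissible prime does not divide $6n$, and it is $p'$-negligible for all these $p'$.

\begin{lem}\label{lem:negl}
Let $L$ be $F$ or $F_0$, and let $\lambda$ be a prime of $L$ above a $p$-negligible prime $\ell$.
Then every element of $\varepsilon H^1(L,\Z/3)$ is unramified at $\lambda$, and every element of $\varepsilon(L^\times/3)$ has valuation divisible by $3$ at $\lambda$.
\end{lem}
\begin{proof}
The three factors of $G$ have coprime orders.
Hence the decomposition group of $\ell$ contains an element $\sigma\neq1$ of $H$.
It acts trivially on $\kappa_\lambda^\times/3$: if $\ell=p$, it lies in the inertia group, and otherwise it acts by a power of $\ell\equiv1\pmod3$.
So $\varepsilon$ kills both $\bigoplus_{\lambda\mid\ell}\kappa_\lambda^\times/3$ and $\bigoplus_{\lambda\mid\ell}\Z/3$.
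As $\ell\neq3$, the first fact gives the first claim by class field theory.
The second fact gives the second claim.
\end{proof}

\begin{lem}\label{lem:cheb}
Let $L/F(\mu_3)$ be a finite abelian $3$-extension.
Every element of $\Gal(L/F(\mu_3))$ is the Frobenius of infinitely many primes lying above $p$-admissible primes.
\end{lem}
\begin{proof}
The numbers $(-1)^{(p'-1)/2}p'$, for $p'\mid n$ and $p'\neq p$, are independent modulo squares in $F(\mu_3)$.
Adjoin their square roots to $L$, and apply the Chebotarev density theorem to the primes of degree one of $F(\mu_3)$.
\end{proof}

\subsection{Choice of auxiliary primes}

\begin{prop}\label{prop:ST}
There are disjoint finite sets $S=S_p$ and $T=T_p$ of $p$-admissible primes, with $\#S=\#T$, which have the following properties.
\begin{itemize}
\item[(1)] If $\psi\in\varepsilon H^1(F,\Z/3)$ is unramified outside $T$ and locally trivial above $S$, then $\psi=0$.
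\item[(2)] If $x\in\varepsilon(F^\times/3)$ has valuations divisible by $3$ outside $S$ and is a local cube above $T$, then $x=1$.
\end{itemize}
\end{prop}
\begin{proof}
Let $L$ be $F$ or $F_0$.
For disjoint sets $S$ and $T$, each consisting of $r$ admissible primes, put
\[
V(L):=\varepsilon(\OO_{L,S}^\times/3),\qquad W(L):=\varepsilon\bigoplus_{\lambda\mid T}\kappa_\lambda^\times/3 .
\]
The field $L$ is a CM-field not containing $\mu_3$, and complex conjugation acts as $-1$ on $\varepsilon$-parts.
Hence the valuations embed $\varepsilon(\OO_{L,S}^\times\otimes\Z_3)$ with finite index in $(\varepsilon\Z_3[\Gal(L/\Q)])^r$.
It follows that
\begin{equation}\label{eq:dim}
\dim V(L)=\dim W(L).
\end{equation}
Since $\varepsilon\Z_3[G_0]$ is a product of discrete valuation rings, we also get $V(F_0)\simeq(\varepsilon\F_3[G_0])^r$.

We use the exact sequence
\begin{equation}\label{eq:ray}
\OO_{L,S}^\times\to\bigoplus_{\lambda\mid T}\kappa_\lambda^\times\to\Cl_S^T(L)\to\Cl_S(L)\to0,
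\end{equation}
where $\Cl_S(L)$ is the $S$-class group and $\Cl_S^T(L)$ is the $S$-ray class group modulo $\prod_{\lambda\mid T}\lambda$.
By class field theory, statement (1) for $L$ in place of $F$ is equivalent to $\varepsilon(\Cl_S^T(L)\otimes\Z_3)=0$.

\emph{Choice of $S$.}
Consider the unramified extension of $F_0$ with group $\varepsilon(\Cl(F_0)/3)$.
Complex conjugation acts on this group as $-1$.
So the extension is linearly disjoint over $F_0$ from the abelian field $F(\mu_3)$.
By Lemma \ref{lem:cheb}, we can choose $S$ with $\varepsilon(\Cl_S(F_0)\otimes\Z_3)=0$.
Put $r:=\#S$.

\emph{Choice of $T$.}
The abelian group $\Gal(F(\mu_3)/F_0)$ has an element acting as $-1$ on $\mu_3$, so its $H^1$ with coefficients in $\mu_3$ vanishes.
Thus $V(F_0)$ injects into $F(\mu_3)^\times/3$.
The corresponding Kummer extension of $F(\mu_3)$ has group $\Hom(V(F_0),\mu_3)$.

Let $\pi_1,\dots,\pi_r:V(F_0)\to\varepsilon\F_3[G_0]$ be the coordinates of an isomorphism as above.
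Let $h_i(x)\in\F_3\simeq\mu_3$ be the coefficient of the identity in $\pi_i(x)$.
By Lemma \ref{lem:cheb}, we can choose distinct admissible primes $\ell_i\notin S$ such that $h_i$ is the Frobenius of a prime above $\ell_i$.
An element $x\in V(F_0)$ is a cube at all primes above $\ell_i$ if and only if $h_i(\sigma x)=0$ for all $\sigma\in G_0$.
This means that $\pi_i(x)=0$.

With $T:=\{\ell_1,\dots,\ell_r\}$, the map $V(F_0)\to W(F_0)$ is therefore injective.
It is bijective by \eqref{eq:dim}.
By \eqref{eq:ray}, statement (1) holds for $F_0$.

\emph{Proof of (1).}
Suppose that there is a non-zero $\psi$ as in (1).
Since $\Gamma$ is a $3$-group, we may assume that $\psi$ is $\Gamma$-invariant.
The group $H$ acts trivially on $H^2(\Gamma,\Z/3)$, so $\psi$ is the restriction of some $\psi_0\in\varepsilon H^1(F_0,\Z/3)$.
The extension $F/F_0$ is unramified outside $p$, and the primes above $S$ split completely in it.
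Hence $\psi_0$ is locally trivial above $S$ and unramified outside $T\cup\{p\}$.
It is also unramified above $p$, by Lemma \ref{lem:negl}.
Thus $\psi_0=0$, a contradiction.

\emph{Proof of (2).}
By (1) and \eqref{eq:ray}, we have $\varepsilon(\Cl_S(F)\otimes\Z_3)=0$, and $V(F)\to W(F)$ is surjective.
The first fact shows that any $x$ as in (2) lies in $V(F)$.
The second fact and \eqref{eq:dim} show that $V(F)\to W(F)$ is injective.
Hence $x=1$.
\end{proof}

\subsection{The Mordell--Weil group}

\begin{prop}\label{prop:rank}
Let $E=E_{a,b}$ with $a,b\in\Z$ and $\Delta\neq0$.
Assume that the primes in $S$ are of type I, the primes in $T$ are of type II, and all other prime divisors of $\Delta$ are $p$-negligible.
Then $\varepsilon(E(F)\otimes\Q)=0$.
\end{prop}
\begin{proof}
Let $\phi:E\to E':=E/\langle P\rangle$, and let $\hat\phi$ be the dual isogeny.
Their kernels are $\Z/3$ and $\mu_3$, so we have $G$-equivariant injections
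\[
\delta:E'(F)/\phi E(F)\hookrightarrow H^1(F,\Z/3),\qquad
\hat\delta:E(F)/\hat\phi E'(F)\hookrightarrow F^\times/3 .
\]
Let $\lambda$ be a prime of $F$ above $\ell$.

If $\ell\nmid\Delta$, then $P$ generates a constant subgroup scheme of the smooth model, even for $\ell=3$.
Thus $\phi$ and $\hat\phi$ extend to isogenies over $\Z_\ell$ with kernels $\Z/3$ and $\mu_3$.
So the image of $\delta$ is unramified at $\lambda$, and the image of $\hat\delta$ has valuations divisible by $3$ at $\lambda$.
If $\ell$ is $p$-negligible, the same holds for the $\varepsilon$-parts by Lemma \ref{lem:negl}.

If $\ell\in S$, then by Lemma \ref{lem:tate} the isogeny $\phi$ induces the natural surjection $F_\lambda^\times/q^\Z\to F_\lambda^\times/\tau^\Z$ on local points.
So the image of $\delta$ is trivial at $\lambda$.

If $\ell\in T$, then $\phi$ is the map $w\mapsto w^3$ to the Tate curve with parameter $q^3$.
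Hence $\hat\phi$ induces the natural surjection $F_\lambda^\times/q^{3\Z}\to F_\lambda^\times/q^\Z$.
So the image of $\hat\delta$ is trivial at $\lambda$.

By Proposition \ref{prop:ST}, the $\varepsilon$-parts of both images vanish.
The exact sequence
\[
E'(F)/\phi E(F)\xrightarrow{\ \hat\phi\ }E(F)/3\to E(F)/\hat\phi E'(F)\to0
\]
gives $\varepsilon(E(F)/3)=0$.
Since $E(F)$ is finitely generated, the claim follows.
\end{proof}

\section{Construction of the elliptic curves}\label{s:construction}

\subsection{Definition of the curves}

For each prime $p\mid n$, we apply \S\ref{s:eis} with $m$ equal to the $p$-part of $n$.
We fix $N_p$, $b_p$, $S_p$ and $T_p$ as in Propositions \ref{prop:atp}, \ref{prop:nonzero} and \ref{prop:ST}.
The sets $S_p,T_p$ for $p\mid n$ are pairwise disjoint, by the definition of admissible primes.
With $N:=\max_pN_p$, put
\[
A:=\prod_{p\mid n}\prod_{\ell\in S_p}\ell,\qquad B:=\prod_{p\mid n}\prod_{\ell\in T_p}\ell,\qquad D:=(2n)^{2N}.
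\]
These integers are pairwise coprime and congruent to $1$ modulo $3$.
We also fix distinct primes $\ell_p\nmid6nAB$ with the property in Proposition \ref{prop:nonzero}.

\begin{lem}\label{lem:primes}
There are triples of distinct primes $r_1,r_2,r_3$, with $\min_ir_i$ arbitrarily large, such that
\begin{equation}\label{eq:ternary}
D^3r_1=Br_2+27(Ar_3)^n
\end{equation}
and the following conditions hold for every $p\mid n$.
\begin{itemize}
\item[(a)] The primes $r_1,r_2,r_3$ are $p$-negligible.
\item[(b)] $D^3r_1\equiv1\pmod A$.
\item[(c)] $(Ar_3)^n\equiv b_pD^3r_1\pmod{\ell_p}$.
\end{itemize}
\end{lem}
\begin{proof}
Conditions (a)--(c) are congruence conditions.
By Proposition \ref{prop:circle}, it suffices to find for each prime $\ell$ a solution $(x_1,x_2,x_3)\in(\Z_\ell^\times)^3$ of \eqref{eq:ternary} satisfying the conditions at $\ell$.
In each case we choose two coordinates, and the equation determines the third as a unit.

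If $\ell=2$ or $3$, take $x_1=x_3=1$; for $\ell=3$ we get $x_2\equiv1\pmod3$.
If $\ell\mid A$, take $x_1=D^{-3}$ and $x_3=1$.
If $\ell\mid B$, take $x_2=x_3=1$.
If $\ell=\ell_p$, take $x_3=1$ and $x_1=A^n/(b_pD^3)$; then $x_2$ is a unit because $\ell_p\nmid1-27b_p$.

If $\ell=p\mid n$, take $x_1=-1$.
Then $x_2\equiv\gamma x_3^n\pmod p$ with $\gamma:=-27A^n/B$.
We need both $x_3$ and $\gamma x_3^n$ to be non-trivial in $H_p$.
\begin{itemize}
\item Suppose that $\#H_p>2$, and let $g$ be a generator.
Then $g$ and $g^2$ are non-trivial.
Also $g^n\neq g^{2n}$, since $n$ is odd and $\#H_p$ is even.
So a lift of $g$ or of $g^2$ can serve as $x_3$.
\item Suppose that $\#H_p=2$.
As $p\geq5$, we have $p\equiv1\pmod3$, so $-27$ is a square modulo $p$.
Moreover, $A$ and $B$ have the same Legendre symbol modulo $p$, because $\#S_{p'}=\#T_{p'}$ for all $p'$.
Hence $\gamma$ is trivial in $H_p$, and we take $x_3=-1$.
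\end{itemize}

For all remaining $\ell$, take $x_3=1$ and any unit $x_2$ with $Bx_2\not\equiv-27A^n\pmod\ell$.

Finally, if two of the large primes $r_i$ were equal, then all three would be equal by \eqref{eq:ternary}.
This is impossible for large $r_i$, since $n>1$.
\end{proof}

\begin{defn}\label{def:E}
For a triple as in Lemma \ref{lem:primes} with $\min_ir_i$ sufficiently large, we put
\[
a:=Dr_1,\qquad b:=r_1^2(Ar_3)^n,\qquad E:=E_{a,b}.
\]
\end{defn}

By \eqref{eq:ternary}, we have
\begin{equation}\label{eq:disc}
\Delta=r_1^8\,(Ar_3)^{3n}\,Br_2,\qquad \frac{b}{a^3}=\frac{(Ar_3)^n}{D^3r_1}.
\end{equation}
The prime divisors of $Ar_3$ are of type I, and those of $Br_2$ are of type II.
At $r_1$, the equation is minimal and $r_1\mid c_4$, so the reduction is additive.

\subsection{Proof of Theorem \ref{thm:main}}\label{ss:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $E$ be as in Definition \ref{def:E}.
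Since $\ord_{r_2}j(E)=-1$ and $r_2$ is arbitrarily large, we obtain infinitely many $j$-invariants and can avoid any finite set.
Claim (1) follows from \eqref{eq:disc} and Lemma \ref{lem:surj}.

To prove (2), fix $p\mid n$ and let $m$ be the $p$-part of $n$.
Put $F=F_p$ and $\varepsilon=\varepsilon_p$.
Choose a generator $\zeta$ of $\mu_m\subset F$.
We write the restriction of $z_{a,b}$ to $F$ as
\[
s_p\otimes\zeta\in H^1(F,E[m])\otimes\mu_m .
\]
This restriction is $\Gal(F/\Q)$-invariant, so $\sigma s_p=\chi_{\cyc}(\sigma)^{-1}s_p$.
In particular, $\varepsilon s_p=s_p$.

\emph{Step 1: $s_p$ has order $m$.}
By (1), the image of $\Gal(\ol\Q/F)$ in $\Aut(E[p])$ contains ${\rm SL}_2(\F_p)$.
Hence $E(F)[p]=0$, and both of the natural maps
\[
H^1(\Q,E[p]\otimes\mu_p)\to H^1(\Q,E[m]\otimes\mu_m)\to H^1(F,E[m]\otimes\mu_m)
\]
are injective.
The first one sends $\bar z_{a,b}$ to $(m/p)z_{a,b}$.
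By (c) and Proposition \ref{prop:nonzero}, we have $\bar z_{a,b}\neq0$.
This proves the assertion.

\emph{Step 2: $s_p$ lies in the Selmer group $\Sel_m(E/F)$.}
The field $F$ has no real place.
Let $\lambda$ be a prime of $F$ above $\ell$.
We show that $s_p$ maps to zero in $H^1(F_\lambda,E)$.

If $\ell=p$, then $z_{a,b}$ is already zero over $\Q_p$, by Proposition \ref{prop:atp}.

If $\ell\nmid p\Delta$, then $(a,b)\in Y(\Z_\ell)$, so $s_p$ is unramified at $\lambda$.
Since $E$ has good reduction, unramified classes in $H^1(F_\lambda,E)$ vanish.

If $\ell=r_1$, then $\ell$ is unramified in $F$, being large.
So $E$ has additive reduction over $F_\lambda$.
As $p\geq5$ and $p\ne\ell$, we get $E(F_\lambda)/m=0$.
By local duality, $H^1(F_\lambda,E)[m]=0$.

It remains to treat the primes of type I and II.
We claim that $\iota(z_{a,b})=1$ over the field $k$ of Lemma \ref{lem:tate}.
For type II, this is Proposition \ref{prop:mult} (2).
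For type I, by Proposition \ref{prop:mult} (1) and \eqref{eq:disc}, we need the unit $D^3r_1$ to be an $m$-th power in $\Q_\ell$.
If $\ell\mid A$, this follows from (b).
If $\ell=r_3$, then $\ell\not\equiv1\pmod p$ by (a), so every unit is an $m$-th power.

By \eqref{eq:tate}, the restriction of $s_p$ to $kF_\lambda$ therefore comes from $H^1(kF_\lambda,\mu_m)$.
The map $\mu_m\to E(\ol\Q_\ell)$ factors through $\ol\Q_\ell^\times$.
By Hilbert's Theorem 90, the image of $s_p$ in $H^1(kF_\lambda,E)$ is zero.
Since $[kF_\lambda:F_\lambda]\leq2$ and $m$ is odd, the same holds over $F_\lambda$.

\emph{Step 3: passage to $\Sha$.}
By (a) and the definition of admissible primes, every prime divisor of $\Delta$ outside $S_p\cup T_p$ is $p$-negligible.
Thus Proposition \ref{prop:rank} gives
\begin{equation}\label{eq:rank}
\varepsilon(E(F)\otimes\Q)=0 .
\end{equation}
Together with $E(F)[p]=0$, this yields $\varepsilon(E(F)/m)=0$.
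Hence the map
\[
\varepsilon\Sel_m(E/F)\to\Sha(E/F)
\]
is injective.
Since $[K:F]$ is prime to $p$, restriction to $K$ is injective on $\Sha(E/F)[m]$.
So the image of $s_p$ in $\Sha(E/K)$ has order $m$.

The sum of these images over $p\mid n$ is the required element $s$.
\end{proof}

\section{The case when $K=\Q(\mu_p)$}\label{s:prime}

\begin{proof}[Proof of Theorem \ref{thm:app}]
Restriction along an extension of degree prime to $p$ is injective on $\Sha[p]$.
For $p=2,3$, claims (i) and (ii) therefore follow from the results over $\Q$ in \cite{Kra83} and \cite{Mat07}.
Let $p\geq5$.
It suffices to prove (i) for $K=\Q(\mu_p)$, where it is Theorem \ref{thm:main} with $n=p$.
For the rest of the proof, let $K=\Q(\mu_p)$, and let $E$ and $s$ be as in \S\ref{ss:proof}.

(ii) Let $K^+$ be the maximal real subfield of $K$.
If $p\equiv3\pmod4$, then $K=K^+(\sqrt{-p})$.
Let $E^{(-p)}$ be the quadratic twist of $E$ by $-p$.
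Then $\Sha(E^{(-p)}/K^+)[p]$ is the part of $\Sha(E/K)[p]$ on which complex conjugation acts as $-1$.
This part contains $s$.

(iii) The group $G=\Gal(K/\Q)$ acts on the Weil restriction $W:=\Res_{K/\Q}E$.
Let $\varepsilon'\in\Q[G]$ be the sum of the idempotents of the faithful characters of $G$.
Let $J$ and $J'$ be the images of the endomorphisms $(p-1)\varepsilon'$ and $(p-1)(1-\varepsilon')$ of $W$.
Then $\dim J=\varphi(p-1)$, and $J\times J'\to W$ is an isogeny whose kernel is killed by $p-1$.
Hence
\[
J(\Q)\otimes\Q\simeq\varepsilon'(E(K)\otimes\Q),\qquad \Sha(J/\Q)[p]\simeq\varepsilon'\,\Sha(E/K)[p].
\]
The first group vanishes by \eqref{eq:rank}, since $\varepsilon'\varepsilon=\varepsilon'$.
The second contains $s$.
Finally, $J$ is geometrically isogenous to a power of $E$, so it has bad reduction at $r_2$.
As $r_2$ is unbounded, we obtain infinitely many isogeny classes.
\end{proof}

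\appendix
\section{A ternary equation in primes}\label{s:app}

The following is a routine application of the circle method of Vinogradov and Hua.
We include a proof because we need both coefficients and congruence conditions.

\begin{prop}\label{prop:circle}
Let $n\geq2$ and $M\geq1$, and let $c_1,c_2,c_3$ be integers with $c_1>0>c_2,c_3$.
Suppose that $x_1,x_2,x_3\in\widehat\Z^\times$ satisfy $c_1x_1+c_2x_2+c_3x_3^n=0$.
Then the equation
\[
c_1r_1+c_2r_2+c_3r_3^n=0
\]
has solutions in primes $r_i\equiv x_i\pmod M$ with $\min_ir_i$ arbitrarily large.
\end{prop}

Put $\ee(t):=\exp(2\pi\sqrt{-1}\,t)$ and $\cL:=\log X$.
Besides the Siegel--Walfisz theorem, we use the following consequence of \cite[Theorem 10]{Hua65} and partial summation.
There is a constant $C=C(n)$ such that
\begin{equation}\label{eq:hua}
\sum_{\substack{r\leq X\text{ prime}\\ r\equiv x_3\ (M)}}(\log r)\,\ee(\alpha r^n)\ll_{n,M} X\cL^{-2}
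\end{equation}
whenever $|\alpha-h/d|\leq X^{-n}$ with $(h,d)=1$ and $\cL^C<d\leq X^n\cL^{-C}$.

\begin{proof}
Put $(k_1,k_2,k_3):=(1,1,n)$, $U:=X^n$ and $X_i:=U^{1/k_i}$.
Define
\[
S_i(\alpha):=\sum_{\substack{r\leq X_i\text{ prime}\\ r\equiv x_i\ (M)}}(\log r)\,\ee(c_i\alpha r^{k_i}).
\]
Then $\int_0^1S_1S_2S_3\,d\alpha$ counts the solutions with $r_i\leq X_i$, with weight $\prod_i\log r_i$.
The solutions in which some $r_i$ is below a fixed bound contribute $O(U\cL^2)=o(UX)$.
So it suffices to show that the integral is $\gg UX$.

Put $Q:=|c_3|\cL^C$.
The major arcs consist of the points $\alpha=\xi+\beta$, where $\xi\in\Q/\Z$ has order at most $Q$ and $|\beta|\leq Q/U$.

\emph{Minor arcs.}
By Dirichlet's theorem, there is a reduced fraction $h/d$ with $d\leq U\cL^{-C}$ and $|c_3\alpha-h/d|\leq\cL^C/(dU)$.
If $\alpha$ is not on a major arc, then $d>\cL^C$.
In that case \eqref{eq:hua} gives $S_3(\alpha)\ll X\cL^{-2}$.
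By the Cauchy--Schwarz inequality and Parseval's identity, $\int_0^1|S_1S_2|\,d\alpha\ll U\cL$.
Hence the minor arcs contribute $o(UX)$.

\emph{Major arcs.}
Using the Haar probability measure on $\widehat\Z^\times$, put
\[
g_i(\xi):=\int_{y\equiv x_i\ (M)}\ee(c_i\xi y^{k_i})\,dy .
\]
Put also $I_i(\beta):=\int_0^1\ee(c_i\beta t^{k_i})\,dt$.
On the major arcs, the Siegel--Walfisz theorem gives
\[
S_i(\xi+\beta)=X_i\Bigl(g_i(\xi)I_i(U\beta)+O\bigl(\exp(-c\sqrt{\cL})\bigr)\Bigr)
\]
for some $c>0$.
The major arcs have total length $O(Q^3/U)$, so they contribute
\[
UX\Bigl(\sum_{\ord\xi\leq Q}(g_1g_2g_3)(\xi)\cdot\int_{-Q}^{Q}(I_1I_2I_3)(\beta)\,d\beta+o(1)\Bigr).
\]

Since $I_1I_2\ll\beta^{-2}$, the integral converges absolutely as $Q\to\infty$.
By Fourier inversion, its limit is $c_1^{-1}$ times the area of
\[
\{(t_2,t_3)\in[0,1]^2 : |c_2|t_2+|c_3|t_3^n\leq c_1\},
\]
which is positive.

The sum over all $\xi\in\Q/\Z$ is formally the product of the sums $\mathfrak S_\ell$ over $\xi\in\Q_\ell/\Z_\ell$ of the corresponding $\ell$-adic integrals.
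Each $\mathfrak S_\ell$ is a finite sum, because the distribution of $c_1y_1$ on $\Z_\ell$ has a locally constant density.
It equals the value at $0$ of the locally constant density of $c_1y_1+c_2y_2+c_3y_3^n$.
By assumption, $0$ lies in the support of this density, so $\mathfrak S_\ell>0$.

For $\ell\nmid nMc_1c_2c_3$, the term $\xi=0$ equals $1$, and the only other non-zero terms have $\xi$ of order $\ell$.
For these, the first two integrals equal $-1/(\ell-1)$, and the third is $O(n\ell^{-1/2})$ by the bound for Gauss sums.
The absolute values of these terms add up to $O(n\ell^{-3/2})$.
Hence the sum over $\xi$ converges absolutely to $\prod_\ell\mathfrak S_\ell>0$, and the proposition follows.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bei86}
A.~A. Beilinson.
Higher regulators of modular curves.
\emph{Contemp. Math.} 55, Part I, 1986.

\bibitem{BG86}
S.~Bloch and D.~Grayson.
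$K_2$ and $L$-functions of elliptic curves: computer calculations.
\emph{Contemp. Math.} 55, Part I, 1986.

\bibitem{BJK09}
D.~Byeon, D.~Jeon, and C.~H. Kim.
Rank-one quadratic twists of an infinite family of elliptic curves.
\emph{J. Reine Angew. Math.} 633, 2009.

\bibitem{Cas64}
J.~W.~S. Cassels.
Arithmetic on curves of genus 1. VI. The Tate--\v{S}afarevi\v{c} group can be arbitrarily large.
\emph{J. Reine Angew. Math.} 214/215, 1964.

\bibitem{CS10}
P.~L. Clark and S.~Sharif.
Period, index and potential $\Sha$.
\emph{Algebra Number Theory} 4, 2010.

\bibitem{Fis01}
T.~Fisher.
Some examples of 5 and 7 descent for elliptic curves over $\Q$.
\emph{J. Eur. Math. Soc.} 3, 2001.

\bibitem{FS25}
E.~V. Flynn and A.~Shnidman.
Arbitrarily large $p$-torsion in Tate--Shafarevich groups.
\emph{J. Inst. Math. Jussieu} 24, 2025.

\bibitem{Hua65}
L.~K. Hua.
\emph{Additive Theory of Prime Numbers}.
Transl. Math. Monogr. 13, Amer. Math. Soc., 1965.

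\bibitem{Ken82}
M.~A. Kenku.
On the number of $\Q$-isomorphism classes of elliptic curves in each $\Q$-isogeny class.
\emph{J. Number Theory} 15, 1982.

\bibitem{Kin15}
G.~Kings.
Eisenstein classes, elliptic Soul\'e elements and the $\ell$-adic elliptic polylogarithm.
In \emph{The Bloch--Kato Conjecture for the Riemann Zeta Function}, London Math. Soc. Lecture Note Ser. 418, 2015.

\bibitem{Klo05}
R.~Kloosterman.
The $p$-part of the Tate--Shafarevich groups of elliptic curves can be arbitrarily large.
\emph{J. Th\'eor. Nombres Bordeaux} 17, 2005.

\bibitem{Kra83}
K.~Kramer.
A family of semistable elliptic curves with large Tate--Shafarevitch groups.
\emph{Proc. Amer. Math. Soc.} 89, 1983.

\bibitem{Mat07}
K.~Matsuno.
Construction of elliptic curves with large Iwasawa $\lambda$-invariants and large Tate--Shafarevich groups.
\emph{Manuscripta Math.} 122, 2007.

\bibitem{Mat09}
K.~Matsuno.
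Elliptic curves with large Tate--Shafarevich groups over a number field.
\emph{Math. Res. Lett.} 16, 2009.

\bibitem{Maz78}
B.~Mazur.
Rational isogenies of prime degree.
\emph{Invent. Math.} 44, 1978.

\bibitem{MR18}
B.~Mazur and K.~Rubin.
Diophantine stability (with an appendix by M.~Larsen).
\emph{Amer. J. Math.} 140, 2018.

\bibitem{SS91}
N.~Schappacher and A.~J. Scholl.
The boundary of the Eisenstein symbol.
\emph{Math. Ann.} 290, 1991.

\bibitem{Ser72}
J.-P. Serre.
Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques.
\emph{Invent. Math.} 15, 1972.

\bibitem{SW22}
A.~Shnidman and A.~Weiss.
Elements of prime order in Tate--Shafarevich groups of abelian varieties over $\Q$.
\emph{Forum Math. Sigma} 10, 2022.

\bibitem{Sil94}
J.~H. Silverman.
\emph{Advanced Topics in the Arithmetic of Elliptic Curves}.
Grad. Texts in Math. 151, Springer, 1994.

\bibitem{Sou87}
C.~Soul\'e.
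$p$-adic $K$-theory of elliptic curves.
\emph{Duke Math. J.} 54, 1987.

\end{thebibliography}

\end{document}
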